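\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\vp}{v_\parallel}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Global lubrication limit of the Boltzmann equation to the generalized Reynolds equation with large data}
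\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study a hard-sphere gas between a sliding plate and a curved wall, both diffusely reflecting. The gap is comparable to the mean free path, and the ratio $\ep$ of the gap to the length of the film tends to zero. We prove that the solution of the nonlinear Boltzmann equation exists for all time and converges to a Maxwellian whose density solves the generalized Reynolds equation of Fukui and Kaneko. The convergence holds in a weighted $L^\infty_{x,z,v}$ norm, with an algebraic rate, uniformly in time outside an initial layer. The variations of the density and of the gap, as well as the bearing number, may be arbitrarily large. The initial data may contain a rough non-equilibrium part, which must be small but need not vanish with $\ep$. To our knowledge, this is the first rigorous derivation of the Reynolds equation from the nonlinear Boltzmann equation.
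\end{abstract}

\section{Introduction}

\subsection{The model}
Gas films only a few mean free paths thick occur in magnetic disk drives and in micro-electro-mechanical systems (see \cite{Cer,Sone}). The Navier-Stokes equations do not apply to them, and one has to start from kinetic theory. Let $h$ be a smooth positive function on $\T^2=\R^2/\mathbb Z^2$, and let the gas occupy the region $x\in\T^2$, $0<z<h(x)$. We measure $z$ in mean free paths, $x$ in units of $\ep^{-1}$ mean free paths, and $t$ in units of $\ep^{-2}$ mean free times. The lower plate slides with a constant horizontal velocity $\ep U$, where $|U|$ plays the role of the bearing number. The distribution function $F^\ep(t,x,z,v)$, $v=(\vp,v_3)\in\R^3$, satisfies
\begin{equation}\label{B}
\left\{
\begin{aligned}
&\ep^2\partial_tF^\ep+\ep\vp\cdot\nabla_xF^\ep+v_3\partial_zF^\ep=Q(F^\ep,F^\ep),\\
&F^\ep=\sqrt{2\pi}\,M_w\int_{v'\cdot\nn>0}F^\ep(v')\,v'\cdot\nn\dd v'\quad\text{on the walls, for }v\cdot\nn<0,\\
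&F^\ep|_{t=0}=F^{\ep,in}.
\end{aligned}
\right.
\end{equation}
Here $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. On $z=0$ we have $M_w=M(v-\ep U)$ and $\nn=(0,0,-1)$. On $z=h$ we have $M_w=M$, and $\nn$ is the unit vector along $(-\ep\nabla h,1)$. The collision operator is that of hard spheres,
\[
Q(F,G)=\frac12\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,\big(F'G'_*+G'F'_*-FG_*-GF_*\big)\dd\omega\dd v_*,
\]
where primes refer to $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v_*+((v-v_*)\cdot\omega)\omega$.

As $\ep\to0$, one expects $F^\ep\to\rho(t,x)M$, where $\rho$ solves the generalized Reynolds equation
\begin{equation}\label{R}
\partial_t(h\rho)+\dv_x\cJ[\rho]=0,\qquad \cJ[\rho]=\tfrac12h\rho U-h^2D(h\rho)\nabla_x\rho,\qquad\rho|_{t=0}=\rho^{in}.
\end{equation}
The coefficient $D(n)$ is the flow rate of the linearized plane Poiseuille flow at inverse Knudsen number $n$, see Lemma \ref{lem:cell}. If $D(n)$ is replaced by a multiple of $n$, one obtains the compressible form of the classical equation of Reynolds \cite{Rey}. Equation \eqref{R} was derived formally by Fukui and Kaneko \cite{FK} and is the standard model of molecular gas lubrication. Systematic formal expansions for it and for related channel flows can be found in \cite{Sone,Cer,ADTY}.

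The rigorous results that we know concern simpler situations. At the fluid level, Bayada and Chambat \cite{BC} obtained the Reynolds equation from the Stokes system, and Ciuperca, Feireisl, Jai and Petrov \cite{CFJP} from the stationary compressible Navier-Stokes system. At the kinetic level, diffusion limits in thin channels were established for a collisionless gas by Babovsky \cite{Bab}, B\"orgers, Greengard and Thomann \cite{BGT} and Golse \cite{Gol}. Aoki and Degond \cite{AD} studied a model collision operator, and Chen, Chen, Liu and Sone \cite{CCLS} the linearized Boltzmann equation. For the nonlinear equation with diffuse reflection, Guo \cite{Guo} constructed global solutions near a global Maxwellian in a fixed bounded domain. Closest to our setting, Chen, Duan and Zhang \cite{CDZ} did so between two flat plates at rest and proved decay at the rate of the two-dimensional heat equation. These solutions are small perturbations of a constant state, whereas the nonlinearity of \eqref{R} is visible only for density variations of order one. Esposito, Guo, Marra and Wu \cite{EGMW} treated small but $\ep$-independent variations in a different regime, namely steady flows at vanishing Knudsen number. We are not aware of any proof of the passage from \eqref{B} to \eqref{R}, even for a short time.

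The present work gives such a proof for all time. It rests on the following points.
\begin{itemize}
\item We use the modified micro-macro decomposition of Li and Wen \cite{LW}, who studied the light-particle limit of the Navier-Stokes/Vlasov-Fokker-Planck system. They expand around a large solution of the limit system and, following Fang, Qi and Wen \cite{FQW}, subtract from the kinetic flux its limiting expression. The density error then obeys a conservation law without source, and only the errors need to be small. Their estimates use four space derivatives. These are not available here, since Boltzmann solutions in non-convex domains can be discontinuous \cite{Kim}. We show instead that the modified flux is small in a weak sense (Lemma \ref{lem:flux}), and we estimate the density error by duality.

\item The nonlinear term requires pointwise control. A direct use of the $L^2$-$L^\infty$ method of \cite{Guo} costs a factor $\ep^{-1}$, which is far more than the $L^2$ estimate gains. We remove this loss by an iteration over the length scales between the mean free path and the size of the film (Corollary \ref{cor:sup}). The iteration follows the compactness method of Avellaneda and Lin \cite{AL}, under a flatness assumption as in Savin \cite{Sav}.

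\item In \cite{LW}, ill-prepared data are handled by restarting the estimates at a time chosen by the mean value theorem. We do this once at every scale. The macroscopic dissipation that is needed comes from following chords between the two walls (Lemma \ref{lem:chord}), in the spirit of the trajectorial method of \cite{DHHM}.
\end{itemize}

\paragraph{Notation}
\begin{itemize}
\item $C$ and $c$ are positive constants that depend only on $h$, $U$ and $\rho^{in}$. In particular, they do not depend on $\ep$ or on time. The parameter $\ep$ is always assumed to be small. $B_R$ is the disc of radius $R$ centered at a point $X_0\in\R^2$.
\item We set $\Gamma(f,g)=M^{-1}Q(Mf,Mg)$ and $L=-2\Gamma(1,\cdot)=\nu-K$. The collision frequency $\nu$ is comparable to $1+|v|$, and $K$ is an integral operator. The operator whose kernel is the modulus of that of $K$ is written $|K|$.
\item For functions of $v$, we put $\ip fg=\int fgM\dd v$, $\|f\|_2^2=\ip ff$, $\|f\|_\nu^2=\ip{\nu f}f$ and $\|f\|_{1/\nu}^2=\ip{\nu^{-1}f}f$. The part of $f$ orthogonal to $1,v,|v|^2$ is $f^\perp$.
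\item $\|f\|_\infty=\operatorname{ess\,sup}M^{1/4}|f|$, where the supremum is over $v$ and all other free variables. Note that $\|f\|_\nu\le C\|f\|_\infty$.
\end{itemize}
We use the following classical facts (\cite{CIP,GPS}, \cite[Lemma 3]{Guo}). The operators $L$ and $K$ are symmetric, $K$ is bounded for $\|\cdot\|_2$, $\Gamma=\Gamma^\perp$, and
\begin{gather}
\ip{Lf}f\ge c\|f^\perp\|_\nu^2,\qquad\|Lf\|_{1/\nu}\le C\|f^\perp\|_\nu,\label{L}\\
|K||f|\le CM^{-1/2}\|f\|_2,\qquad|K||f|\le C\nu^{-1}M^{-1/4}\|f\|_\infty,\label{K}\\
\|\Gamma(f,g)\|_{1/\nu}\le C(\|f\|_2\|g\|_\nu+\|f\|_\nu\|g\|_2),\qquad\|\nu^{-1}\Gamma(f,g)\|_\infty\le C\|f\|_\infty\|g\|_\infty.\label{Gam}
\end{gather}
Let $\cV=\{|\vp|<1,\ \max h<v_3<\max h+1\}$. All norms on the span of $1,v,|v|^2$ are equivalent, so
\begin{equation}\label{V}
\|f\|_\nu\le C\|f\|_{L^2(\cV)}+C\|f^\perp\|_\nu.
\end{equation}

\subsection{Global well-posedness}
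We first define $D$, and then collect what we need about \eqref{R}. For $n>0$, the Poiseuille problem for $\phi=(\phi_1,\phi_2)(y,v;n)$, $0<y<1$, is
\begin{equation}\label{cell}
v_3\partial_y\phi+nL\phi=\vp,\qquad\phi|_{y=0,\,v_3>0}=\phi|_{y=1,\,v_3<0}=0.
\end{equation}
Let $\cH$ and $\cH'$ be the spaces with squared norms $\int_0^1\|\cdot\|_\nu^2\dd y$ and $\int_0^1\|\cdot\|_{1/\nu}^2\dd y$. The solvability of \eqref{cell} is classical \cite{Cer}. We include the short proof.

\begin{lemma}\label{lem:cell}
Problem \eqref{cell} has a unique solution $\phi\in\cH$. It is smooth in $n$ and odd in $\vp$. The quantities $\|v_3\partial_y\phi\|_{\cH'}$ and $\sup_y\ip{|v_3|\phi}\phi$ are locally bounded in $n$. There is a smooth function $D$ such that, for $i,j\in\{1,2\}$,
\begin{equation}\label{D}
\int_0^1\ip{\phi_i}{v_j}\dd y=D(n)\delta_{ij},\qquad\ip{v_jv_3}{\phi_i|_{y=1}}=\tfrac12\delta_{ij},\qquad\inf_{n>0}D(n)>0.
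\end{equation}
\end{lemma}
\begin{proof}
Let $s\ge0$, $S\in\cH'$, and let $f\in\cH$ solve $v_3\partial_yf+n(L+s\nu)f=S$ with zero incoming data. For each $v$ this is an ordinary differential equation in $y$. Multiplying it by $f$, we get
\begin{equation}\label{cellen}
\tfrac12\sum_{y=0,1}\ip{|v_3|f}f+n\int_0^1\ip{Lf}f\dd y\le\int_0^1\ip Sf\dd y.
\end{equation}
For $v\in\cV$, integrating it gives $|f|\le C\int_0^1|S-nLf|\dd y$. By \eqref{L} and \eqref{V}, $\|f\|_\cH\le C(\|f^\perp\|_\cH+\|S\|_{\cH'})$. Together with \eqref{cellen}, this yields $\|f\|_\cH\le C\|S\|_{\cH'}$, uniformly in $s$ and locally uniformly in $n$. For large $s$ the problem is solvable by a Neumann series, so it is solvable for $s=0$ by the method of continuity. Since $L:\cH\to\cH'$ is bounded, the solution is analytic in $n$. The two local bounds follow from the equation.

By uniqueness, $\phi$ is equivariant under orthogonal transformations of $\vp$ and invariant under $(y,v_3)\mapsto(1-y,-v_3)$. This gives the oddness and the first identity in \eqref{D}. Testing \eqref{cell} with $v_j$ gives $[\ip{v_jv_3}{\phi_i}]_{y=0}^{y=1}=\delta_{ij}$, and the two ends contribute equally. This is the second identity. By the Cauchy-Schwarz inequality it implies $\ip{|v_3|\phi_1}{\phi_1}|_{y=1}\ge c$. Hence $D\ge c$ by \eqref{cellen}.
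\end{proof}

\begin{proposition}\label{prop:R}
Let $\rho^{in}\in C^3(\T^2)$ be positive. Then \eqref{R} has a unique global classical solution, and there are constants $\rho_\pm>0$ such that
\begin{equation}\label{Rbd}
\rho_-\le\rho\le\rho_+,\qquad|\partial_t\rho|+|\nabla_x\rho|\le C\qquad\text{on }[0,\infty)\times\T^2.
\end{equation}
\end{proposition}
\begin{proof}
By the theory of quasilinear parabolic equations \cite[Chapter V]{LSU}, it is enough to prove the upper and lower bounds a priori. Since $\inf D>0$, for $p(p-1)>0$ we have
\begin{equation}\label{moser}
\frac{\mathrm d}{\mathrm dt}\int h\rho^p\dd x\le p(p-1)\Big(-\frac c{p^2}\int|\nabla\rho^{p/2}|^2\dd x+C\int\rho^p\dd x\Big).
\end{equation}
The mass $\int h\rho$ is conserved. The Moser-Alikakos iteration \cite{Ali} with $p=2^j$, $j\ge1$, therefore gives $\rho\le\rho_+$. It follows that $\rho(t)\ge c$ on a set of measure at least $c$. Poincar\'e's inequality then gives $\int\rho^p\le C\int|\nabla\rho^{p/2}|^2+C$, uniformly for $-1<p<0$. For $p=-p_0$ with $p_0$ small, \eqref{moser} thus bounds $\int\rho^{-p_0}$ uniformly in time. The same iteration with $p=-2^jp_0$ gives $\rho\ge\rho_-$.
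\end{proof}

Put $\mathcal I=[\rho_-/2,2\rho_+]$, and let $\Phi'=D$. Then
\[
\cJ[\rho]=-\nabla_x\big(h\Phi(h\rho)\big)+\tfrac12h\rho U+\big(\Phi(h\rho)+h\rho D(h\rho)\big)\nabla h.
\]
Consequently, for Lipschitz functions $a,\rho$ with values in $\mathcal I$,
\begin{equation}\label{diff}
\cJ[a]-\cJ[\rho]=-\nabla_x\big(Ah(a-\rho)\big)+Bh(a-\rho),\qquad c\le A\le C,\quad|B|\le C,
\end{equation}
where $A$ and $B$ are continuous. The stability of \eqref{R} is expressed by the dual problem.

\begin{lemma}\label{lem:dual}
Let $A,B$ be as in \eqref{diff}, and let $\zeta_T$ be smooth with $\|\zeta_T\|_{H^2}\le1$. The solution of
\begin{equation}\label{dual}
\partial_t\zeta+A\Delta\zeta+B\cdot\nabla\zeta=0\quad\text{on }[0,T]\times\T^2,\qquad\zeta(T)=\zeta_T,
\end{equation}
satisfies $|\zeta|\le C$. On $I_j=[T-j-1,T-j]\cap[0,T]$, $j\ge0$, it satisfies
\[
\sup_{I_j}\big(\operatorname{osc}\zeta+\|\nabla\zeta\|_{L^2}\big)+\|(\partial_t\zeta,\nabla^2\zeta)\|_{L^2(I_j\times\T^2)}\le Ce^{-cj}.
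\]
\end{lemma}
\begin{proof}
The solution exists in $W^{2,1}_p$ for all $p<\infty$ \cite[Chapter IV]{LSU}, and it is bounded by the maximum principle. The Krylov-Safonov Harnack inequality \cite{KS} depends only on the bounds in \eqref{diff}. Applied to $\zeta-\min\zeta(t)$ and $\max\zeta(t)-\zeta$, it gives $\operatorname{osc}\zeta(t-1)\le(1-c)\operatorname{osc}\zeta(t)$. Next we multiply \eqref{dual} by $\Delta\zeta$ and use $\|\nabla\zeta\|_{L^2}^2\le\operatorname{osc}\zeta\,\|\Delta\zeta\|_{L^2}$. We find
\[
-\frac{\mathrm d}{\mathrm dt}\|\nabla\zeta\|_{L^2}^2+c\|\Delta\zeta\|_{L^2}^2\le C(\operatorname{osc}\zeta)^2.
\]
The remaining bounds follow from Poincar\'e's inequality and the equation.
\end{proof}

\subsection{The error system}
We work mostly in the microscopic variables $\tau=t/\ep^2$ and $X=x/\ep$, and use the same letter for a function in both sets of variables. All functions are extended periodically to
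\[
\Omega=\{Y=(X,z):X\in\R^2,\ 0<z<H(X)\},\qquad H(X)=h(\ep X),\qquad|\nabla_XH|\le C\ep.
\]
Write $F^\ep=MG$. On the walls, put $\Pi G=\sqrt{2\pi}\int_{v\cdot\nn>0}GM\,v\cdot\nn\dd v$, so that $\Pi1=1$. The values of $\Pi G$ on the lower and upper wall are denoted by $f_0(\tau,X)$ and $f_1(\tau,X)$. Then \eqref{B} becomes
\begin{equation}\label{G}
\partial_\tau G+v\cdot\nabla_YG=\Gamma(G,G),\qquad G|_{z=0}=Wf_0,\quad G|_{z=H}=f_1\quad\text{for }v\cdot\nn<0.
\end{equation}
The factor $W=M(v-\ep U)/M(v)$ satisfies
\begin{equation}\label{W}
\|W-1-\ep U\cdot v\|_\infty\le C\ep^2,\qquad\int_{v_3>0}(W-1)Mv_3\dd v=0.
\end{equation}
The mass per unit area and its flux,
\[
m=\int_0^H\ip G1\dd z,\qquad b=\int_0^H\ip G\vp\dd z,
\]
obey $\partial_\tau m+\dv_Xb=0$, because no mass crosses the walls.

Fix a smooth probability density $\beta(X)$ supported in the unit disc. We define the averaged density, the remainder and the modified flux by
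\begin{equation}\label{dec}
a=\frac{\beta*m}{\beta*H},\qquad g=G-a,\qquad\tilde b=b-\ep\cJ[a]=b-\frac\ep2HaU+H^2D(Ha)\nabla_Xa.
\end{equation}
For any constant $k$ we have $a-k=\beta*(m-kH)/(\beta*H)$, and $b$ does not change if $G$ is replaced by $G-k$. Hence
\begin{equation}\label{a}
\big(|a-k|^2+|\nabla_Xa|^2+|\partial_\tau a|^2\big)(\tau,X)\le C\int_{|X'-X|<1}\int_0^{H}\|G-k\|_2^2\dd z\dd X'.
\end{equation}
Since $\Gamma(G,G)=-aLg+\Gamma(g,g)$, the error system reads
\begin{equation}\label{err}
\left\{
\begin{aligned}
&\partial_t(m-h\rho)+\dv_x\big(\cJ[a]-\cJ[\rho]+\tilde b/\ep\big)=0,\\
&\partial_\tau g+v\cdot\nabla_Yg+aLg=\Gamma(g,g)-\partial_\tau a-\vp\cdot\nabla_Xa.
\end{aligned}
\right.
\end{equation}

The dissipation $\sd$ and the local errors $\se_0,\se$ are the nonnegative functions of $(\tau,X)$ given by
\begin{align*}
\sd^2&=\int_0^H\|G^\perp\|_\nu^2\dd z+\sum_{z=0,H}\int_{v\cdot\nn>0}|G-\Pi G|^2M\,v\cdot\nn\dd v,\qquad\se_0^2=\int_0^H\|g\|_\nu^2\dd z,\\
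\se^2&=\ep^2+\se_0^2+|\nabla_Xa|^2+|\partial_\tau a|^2+|f_0-a|^2+|f_1-a|^2.
\end{align*}
With the weight $\psi_r=(2\pi r^2)^{-1}e^{-|X-X_0|/r}$, the energy at scale $r$ and its time average before a time $\tau_0$ are
\[
\cE_r(\tau;k)=\int_\Omega\psi_r\|G(\tau)-k\|_2^2\dd Y,\qquad E(r;k)^2=\frac1{r^2}\int_{\tau_0-r^2}^{\tau_0}\cE_r(\tau;k)\dd\tau.
\]

\subsection{Main results}
A solution of \eqref{B} will mean a distributional solution for which $\|F^\ep/M\|_\infty$ is finite on bounded time intervals. Such a solution is weakly-$*$ continuous in time, has bounded traces, and satisfies Green's formula and the integral equation along characteristics (see \cite{Mis,Guo}). We measure the initial error by
\[
\delta^{in}=\big\|M^{-3/4}(F^{\ep,in}-\rho^{in}M)\big\|_{L^\infty},\qquad\kappa=\ep^{1/8}+\|m|_{t=0}-h\rho^{in}\|_{H^{-1}(\T^2)}.
\]
Note that $\kappa\le\ep^{1/8}+C\delta^{in}$.

\begin{theorem}\label{thm1}
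Let $h\in C^\infty(\T^2)$ and $\rho^{in}\in C^3(\T^2)$ be positive, let $U\in\R^2$, and let $\rho$ be given by Proposition \ref{prop:R}. There are $\ep_0,\delta_0>0$ such that, if $0<\ep\le\ep_0$, $F^{\ep,in}\ge0$ and $\delta^{in}\le\delta_0$, then \eqref{B} has a unique global solution. This solution is nonnegative, and
\begin{equation}\label{main1}
\sup_{t\ge0}\big\|M^{-3/4}(F^\ep-\rho M)(t)\big\|_{L^\infty}\le C(\delta^{in}+\kappa^{1/9}).
\end{equation}
\end{theorem}

\begin{remark}
There is no restriction on $\max\rho^{in}/\min\rho^{in}$, on $\max h/\min h$ or on $|U|$. Thus the solutions need not be close to any global Maxwellian. No regularity or compatibility condition is imposed on $F^{\ep,in}$.
\end{remark}

The second result shows that the term $\delta^{in}$ is present only in an initial layer.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1},
\begin{equation}\label{main2}
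\sup_{t\ge\kappa^{2/9}}\big\|M^{-3/4}(F^\ep-\rho M)(t)\big\|_{L^\infty}\le C\kappa^{1/9}.
\end{equation}
Moreover, \eqref{R} has a positive steady solution $\rho_\infty$ with $\int h\rho_\infty=\int h\rho^{in}$, and
\begin{equation}\label{main3}
\big\|M^{-3/4}(F^\ep(t)-\rho_\infty M)\big\|_{L^\infty}\le C(\kappa^{1/9}+e^{-ct})\qquad\text{for all }t\ge0.
\end{equation}
If $\kappa\to0$ as $\ep\to0$, then $\ep^{-1}\int_0^h\int\vp F^\ep\dd v\dd z\rightharpoonup\cJ[\rho]$ in $L^2((0,T)\times\T^2)$ for every $T>0$.
\end{theorem}

\begin{remark}
For example, let $F^{\ep,in}=(\rho^{in}+g^{in})M\ge0$, where $g^{in}$ is independent of $\ep$, $\|g^{in}\|_\infty\le\delta_0$ and $\int_0^h\ip{g^{in}}1\dd z=0$. These data are ill-prepared, and \eqref{main2} gives the rate $\ep^{1/72}$. We do not expect this exponent to be sharp. The theorems do not cover vacuum, a variable wall temperature, a time-dependent gap, or data far from local equilibrium.
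\end{remark}

The paper is arranged as follows. Section \ref{sec:2} contains the \textit{a priori} estimates, first in $L^2$ and then pointwise. Theorem \ref{thm1} is proved in Section \ref{sec:3}, and Theorem \ref{thm2} in Section \ref{sec:4}.

\section{\textit{A priori} estimates}\label{sec:2}
We begin with local existence, with constants that are uniform in $\ep$.

\begin{proposition}\label{prop:loc}
For each $T_0>0$ there is $C_{T_0}\ge1$ with the following property. If $G(\tau_1)\ge0$ and $\|(G-\rho)(\tau_1)\|_\infty+\ep$ is small enough in terms of $T_0$, then \eqref{G} has a unique solution on $[\tau_1,\tau_1+T_0]$. It is nonnegative, and
\[
\|G-\rho\|_\infty\le C_{T_0}\big(\|(G-\rho)(\tau_1)\|_\infty+\ep\big).
\]
\end{proposition}
\begin{proof}
Let $\alpha(\tau,X)$ take values in $\mathcal I$, and consider the linear problem
\begin{equation}\label{lin}
\partial_\tau R+v\cdot\nabla_YR+\alpha LR=S,\qquad R=\Pi R+q\quad\text{on the walls, for }v\cdot\nn<0.
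\end{equation}
Let $s_b(Y,v)$ be the backward time of flight to a wall, and $s_*=\min\{s_b,\tau-\tau_1\}$. Then \eqref{lin} means
\begin{equation}\label{mild}
R(\tau,Y,v)=e^{-\nu\int_0^{s_*}\alpha}R_*+\int_0^{s_*}e^{-\nu\int_0^s\alpha}(\alpha KR+S)(\tau-s,Y-sv,v)\dd s.
\end{equation}
Here $\alpha$ is integrated along the characteristic, and $R_*$ is the value of $\Pi R+q$ or of the initial datum at its foot. At any point of a wall, the outgoing velocities with $|\vp|\le1\le|v_3|\le2$ have crossed the gap, so $s_b\ge c$ for them. Therefore, for each $c_1>0$ there is $c_0>0$ such that
\begin{equation}\label{contr}
\Pi\big[e^{-c_1\nu s_b}\big]\le1-c_0\qquad\text{on both walls}.
\end{equation}
Regard \eqref{mild} as a fixed point equation for the pair $(R,\Pi R)$, and insert the weight $e^{-\Lambda(\tau-\tau_1)}$ in the supremum norms. By \eqref{K} and \eqref{contr}, the homogeneous part of the map sends a pair with norms $(N_1,N_2)$ to a pair with norms at most
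\[
\big(CN_2+CN_1/\Lambda,\ (1-c_0)N_2+CN_1/\Lambda\big).
\]
For large $\Lambda$, it is a contraction for the norm $N_1+2CN_2/c_0$. So \eqref{lin} is uniquely solvable, and $\|R\|_\infty\le C_{T_0}(\|R(\tau_1)\|_\infty+\|S/\nu\|_\infty+\|q\|_\infty)$.

The function $R=G-\rho$ has to solve \eqref{lin} with $\alpha=\rho$ and $S=\Gamma(R,R)-\ep^2\partial_t\rho-\ep\vp\cdot\nabla_x\rho$. On the lower wall $q=(W-1)(\rho+\Pi R)$, and on the upper wall $q=0$. By \eqref{Gam}, \eqref{Rbd} and \eqref{W}, the contraction principle gives a solution with the stated bound.

Finally, split $\Gamma(G,G)=\Gamma^+(G,G)-\nu[G]G$ into gain and loss terms. Since $G$ is close to $\rho$, we have $\nu[G]\ge c\nu$. Let $u$ be the negative part of $G$, or the modulus of the difference between $G$ and another solution. Then $u$ satisfies the inequality corresponding to \eqref{mild}, with zero initial datum, damping $\nu[G]$, wall values $W\Pi u$ and $\Pi u$, and source $C(\Gamma^+(M^{-1/4},u)+M^{-1/4}\nu[u])$. By Grad's kernel estimate \cite{CIP} for the Maxwellian $M^{3/4}$, this source is a bounded operator of $u$ in the norm $\sup M^{5/8}|u|$. The contraction argument above applies in that norm for small $\ep$, and gives $u=0$.
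\end{proof}

\begin{theorem}\label{thm:apriori}
There is $\delta_*>0$ such that the following holds when $\ep$ and $\delta^{in}$ are small enough. Let $G$ be a solution with $\|(G-\rho)(t)\|_\infty\le\delta_*$ for $0\le t\le T$. Then, for every interval $I\subset[0,T]$ of length at most one,
\begin{equation}\label{ap1}
\int_I\int_{\T^2}\se^2\dd x\dd t\le C\ep^2,\qquad\int_I\int_{\T^2}\int_0^h\|G-\rho\|_2^2\dd z\dd x\dd t\le C\kappa^{2/3},
\end{equation}
and for $0\le t\le T$,
\begin{equation}\label{ap2}
\|(G-\rho)(t)\|_\infty\le C\kappa^{1/9}+C\delta^{in}\mathbf 1_{\{t<\kappa^{2/9}\}}.
\end{equation}
\end{theorem}

The lemmas below use only the assumption
\begin{equation}\label{A}
a\in\mathcal I,\qquad\|g\|_\infty\le\delta_1
\end{equation}
on the time interval under consideration. The small constant $\delta_1$ will be fixed in Lemmas \ref{lem:energy} and \ref{lem:sup}. By \eqref{a} and \eqref{Rbd}, the hypothesis of Theorem \ref{thm:apriori} gives $|a-\rho|\le C(\delta_*+\ep)$. It therefore implies \eqref{A} once $\delta_*$ is small. Under \eqref{A} we have $\se\le C$, and by \eqref{L} and \eqref{Gam},
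\begin{equation}\label{S}
\int_0^H\|\Gamma(G,G)\|_{1/\nu}^2\dd z\le C(\sd^2+\delta_1^2\se_0^2).
\end{equation}

\subsection{Estimates for the error terms}
We first show that the dissipation controls the local error.

\begin{lemma}\label{lem:chord}
If \eqref{A} holds on $[\tau_0-4,\tau_0]$, then
\[
\int_{\tau_0-1}^{\tau_0}\int_{B_1}\se^2\dd X\dd\tau\le C\mathcal D,\qquad\mathcal D:=\int_{\tau_0-4}^{\tau_0}\int_{B_3}(\sd^2+\delta_1^2\se_0^2+\ep^2)\dd X\dd\tau.
\]
\end{lemma}
\begin{proof}
Put $S=\Gamma(G,G)$, $Z_0=(\tau_0-2,\tau_0)\times B_3$ and $Z_1=(\tau_0-4,\tau_0-3)\times B_3$. Given $(\tau,X)\in Z_0$ and $(\tau',X')\in Z_1$, let
\[
v=\frac{(X-X',-H(X'))}{\tau-\tau'}.
\]
These velocities lie in a fixed compact subset of $\{v_3<0\}$. Since $|\nabla_XH|\le C\ep$, the chord from $(X',H(X'))$ to $(X,0)$ lies in $\Omega$. Integrating \eqref{G} along it, we obtain
\[
f_0(\tau,X)-f_1(\tau',X')=(f_0-G)(\tau,X,0,v)+\int_0^{\tau-\tau'}S(\tau-s,(X,0)-sv,v)\dd s.
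\]
For fixed $(\tau,X)$, the map $(\tau',X')\mapsto v$ is injective, with Jacobian $H(X')(\tau-\tau')^{-4}+O(\ep)$. For fixed $v$, the map $(\tau,X,s)\mapsto(\tau-s,(X,0)-sv)$ is injective, with Jacobian $|v_3|$. We square the identity, integrate over $Z_0\times Z_1$, and use \eqref{S}. With $k$ the mean of $f_1$ on $Z_1$, this gives
\begin{equation}\label{f0}
\int_{Z_0}|f_0-k|^2\dd X\dd\tau\le C\mathcal D.
\end{equation}

Now let $(\tau,X)\in Z:=(\tau_0-1,\tau_0)\times B_2$, $v\in\cV$ and $z=\theta H(X)$ with $\theta\in[0,1]$. The backward characteristic reaches the lower wall after the time $s_b=z/v_3\le1$, at $P=(\tau-s_b,X-s_b\vp)\in Z_0$. Thus
\[
G(\tau,X,z,v)-k=f_0(P)-k+(W-1)f_0(P)+\int_0^{s_b}S(\tau-s,Y-sv,v)\dd s.
\]
For fixed $v$ and $\theta$, the map $(\tau,X)\mapsto P$ is injective with Jacobian $1+O(\ep)$. By \eqref{W}, \eqref{S} and \eqref{f0},
\[
\int_Z\int_\cV|G(\tau,X,\theta H,v)-k|^2\dd v\dd X\dd\tau\le C\mathcal D\qquad\text{for all }\theta\in[0,1].
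\]
Integrating in $\theta$ and using \eqref{V}, we get $\int_Z\int_0^H\|G-k\|_\nu^2\le C\mathcal D$. Taking $\theta=1$ and using the wall term in $\sd$, we get $\int_Z|f_1-k|^2\le C\mathcal D$. These two bounds, \eqref{f0} and \eqref{a} control every term of $\se^2$.
\end{proof}

The next lemma is an energy estimate on the diffusive time scale attached to a length $r$.

\begin{lemma}\label{lem:energy}
There is $r_1\ge4$ such that, for $\delta_1$ small, the following holds. Let $r\ge r_1$ and $k\in\R$, and let \eqref{A} hold on $[\tau_1,\tau_2]$ with $\tau_2-\tau_1\le r^2$. Then
\[
\sup_{[\tau_1,\tau_2]}\cE_r(\tau;k)+\int_{[\tau_1+4,\tau_2]}\int\psi_r\se^2\dd X\dd\tau\le C\big(\cE_r(\tau_1;k)+\ep^2r^2\big).
\]
\end{lemma}
\begin{proof}
Multiply \eqref{G} by $2\psi_rRM$, where $R=G-k$, and integrate. On the walls, $R=\Pi R+q$ for incoming velocities, where $q=(W-1)f_0$ or $q=0$. By \eqref{W}, $q$ carries no flux. Hence
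\[
\int R^2M\,v\cdot\nn\dd v=\int_{v\cdot\nn>0}|G-\Pi G|^2M\,v\cdot\nn\dd v-\int_{v\cdot\nn<0}q^2M|v\cdot\nn|\dd v,
\]
and the last integral is $O(\ep^2)$. For the collision term, \eqref{L} and \eqref{Gam} give
\[
\ip{\Gamma(G,G)}R=-a\ip{LG}G+\ip{\Gamma(g,g)}{g^\perp}\le-c\|G^\perp\|_\nu^2+C\delta_1\|g\|_\nu^2.
\]
For the transport term we use $|\nabla\psi_r|\le\psi_r/r$ and $\ip{\vp R}R=\ip{\vp g}g+2(a-k)\ip\vp g$. Moreover, $\int\psi_r|a-k|^2\le C\cE_r$ by \eqref{a}. For any $\theta>0$, we arrive at
\begin{equation}\label{en1}
\frac{\mathrm d}{\mathrm d\tau}\cE_r+c\int\psi_r\sd^2\dd X\le C\Big(\delta_1+\frac1r+\theta\Big)\int\psi_r\se_0^2\dd X+\frac C{\theta r^2}\cE_r+C\ep^2.
\end{equation}

The values of $\psi_r$ on any disc of radius $3$ are comparable. Summing Lemma \ref{lem:chord} over a covering with bounded overlap, we find for $\tau\ge\tau_1+4$
\begin{equation}\label{en2}
\int_{\tau_1+4}^\tau\int\psi_r\se^2\le C\int_{\tau_1}^\tau\int\psi_r(\sd^2+\delta_1^2\se_0^2+\ep^2).
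\end{equation}
On $[\tau_1,\tau_1+4]$ we use instead $\int\psi_r\se_0^2\le C\int\psi_r\sd^2+C\cE_r$. For small $\delta_1$, it follows that
\begin{equation}\label{en3}
\int_{\tau_1}^\tau\int\psi_r\se_0^2\le C\int_{\tau_1}^\tau\int\psi_r(\sd^2+\ep^2)+C\int_{\tau_1}^{\min\{\tau,\tau_1+4\}}\cE_r.
\end{equation}
We integrate \eqref{en1}, insert \eqref{en3}, and choose $\delta_1$, $1/r_1$ and $\theta$ small. This yields
\[
\cE_r(\tau)+c\int_{\tau_1}^\tau\int\psi_r\sd^2\le\cE_r(\tau_1)+C\ep^2r^2+C\int_{\tau_1}^\tau\big(r^{-2}+\mathbf 1_{\{s\le\tau_1+4\}}\big)\cE_r(s)\dd s.
\]
The coefficient in the last integral has integral at most $5$. Gr\"onwall's inequality, \eqref{en2} and \eqref{en3} complete the proof.
\end{proof}

By its definition, the modified flux satisfies $|\tilde b|\le C\se$. We now show that it is of lower order in a weak sense.

\begin{lemma}\label{lem:flux}
Assume \eqref{A}, and let $\ep^{1/2}\le\eta\le1$. Then $\tilde b=\partial_\tau p_0+\dv_Xp_1+p_2$ in the sense of distributions, where
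\[
|p_0|+|p_1|\le C\se,\qquad|p_2|\le C\big(\eta^{1/4}\se+\eta^{-3/2}\se^2\big).
\]
\end{lemma}
\begin{proof}
Let $\chi(v)$ be the indicator function of $\{|v_3|\ge\eta,\ |v|\le\eta^{-1/2}\}$. Put $n=Ha$, and let $\phi$ be given by Lemma \ref{lem:cell}. We claim that
\begin{equation}\label{cut}
\|(1-\chi)(\vp+nK\phi)\|_{\cH'}+\|(1-\chi)\phi\|_\cH\le C\eta^{1/4}.
\end{equation}
For $|v|>\eta^{-1/2}$ we have $\nu^{-1}\le C\eta^{1/2}$. On the rest of the support of $1-\chi$ we have $\int\nu^{-1}\dd v\le C\eta^{1/2}$, while $|\vp+nK\phi|^2M\le C(1+\|\phi\|_2^2)$ by \eqref{K}. This bounds the first term. The second is bounded by the first, as one sees by multiplying $v_3\partial_y\phi+n\nu\phi=\vp+nK\phi$ by $(1-\chi)\phi$.

We test $\eqref{err}_2$ with the vector $\varphi=H\chi(v)\phi(1-z/H,v;Ha)$ and integrate in $z$ and $v$. With $p_0=-\int_0^H\ip g\varphi\dd z$ and $p_1=-\int_0^H\int\varphi\otimes\vp\,gM\dd v\dd z$, we get
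\[
J_1+J_2+J_3=\partial_\tau p_0+\dv_Xp_1+J_4,
\]
where
\begin{align*}
J_1&=\int_0^H\ip g{-v_3\partial_z\varphi+aL\varphi}\dd z,\qquad J_2=\int_0^H\ip{\partial_\tau a+\vp\cdot\nabla_Xa}\varphi\dd z,\\
J_3&=\ip{(v_3-\vp\cdot\nabla_XH)g}\varphi\big|_{z=H}-\ip{v_3g}\varphi\big|_{z=0},\\
J_4&=\int_0^H\big(\ip g{(\partial_\tau+\vp\cdot\nabla_X)\varphi}+\ip{\Gamma(g,g)}\varphi\big)\dd z.
\end{align*}
Clearly $|p_0|+|p_1|\le C\se$.

For $J_1$, equation \eqref{cell} gives
\[
-v_3\partial_z\varphi+aL\varphi=\vp-(1-\chi)(\vp+nK\phi)+nK\big((1-\chi)\phi\big).
\]
Thus $J_1=b+O(\eta^{1/4}\se)$ by \eqref{cut}.

For $J_2$, the term with $\partial_\tau a$ vanishes because $\varphi$ is odd in $\vp$. By \eqref{D} and \eqref{cut},
\[
J_2=H^2D(Ha)\nabla_Xa+O(\eta^{1/4}\se).
\]

For $J_3$, note that $|\vp\cdot\nabla_XH|\le C\ep\eta^{-1/2}<|v_3|$ on the support of $\chi$. So $\varphi$ vanishes for outgoing velocities on both walls. On the upper wall, $g=f_1-a$ does not depend on the incoming velocity. By oddness only the term with $\nabla_XH$ remains there, and it is $O(\eta^{-1/2}\ep\se)$. On the lower wall, \eqref{W} gives
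\[
g=(f_0-a)+\ep aU\cdot v+O(\ep\se M^{-1/4}).
\]
The first term again drops out by oddness. In the second term, removing $\chi$ costs $O(\ep\eta)$, by the Cauchy-Schwarz inequality and the trace bound of Lemma \ref{lem:cell}. Using \eqref{D} and $\ep\le\se$, we obtain
\[
J_3=-\frac\ep2HaU+O(\eta\se+\eta^{-1/2}\se^2).
\]

For $J_4$, the derivatives of $\varphi$ in $(\tau,X)$ are combinations of $\chi\phi$, $\chi\partial_y\phi$ and $\chi\partial_n\phi$ with coefficients $O(\se)$. Since $1+|v|\le2\eta^{-3/2}|v_3|$ on the support of $\chi$, Lemma \ref{lem:cell} gives
\[
\|(1+|v|)\chi\partial_y\phi\|_{\cH'}+\sup_y\|\chi\phi\|_\nu^2\le C\eta^{-3/2}.
\]
With \eqref{Gam}, this shows $|J_4|\le C\eta^{-3/2}\se^2$. Adding the four estimates and recalling \eqref{dec}, we get the lemma.
\end{proof}

\paragraph{Proof of \eqref{ap1}:}
Apply Lemma \ref{lem:energy} on $I$ with $r=1/\ep$ and $k=0$. Then $\cE_r\le C$, and $\psi_r\ge c\ep^2$ on a period cell around $X_0$. The omitted part of $I$ has length at most $4\ep^2$, and $\se\le C$ there. This proves the first estimate in \eqref{ap1}.

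Fix $T'\le T$, and let $\zeta$ solve \eqref{dual} on $[0,T']$ with $A,B$ from \eqref{diff}. Testing $\eqref{err}_1$ with $\zeta$, we find
\begin{equation}\label{id}
\Big[\int(m-h\rho)\zeta\dd x\Big]_0^{T'}=\int_0^{T'}\!\!\int(m-ha)\partial_t\zeta\dd x\dd t+\frac1\ep\int_0^{T'}\!\!\int\tilde b\cdot\nabla\zeta\dd x\dd t.
\end{equation}
We estimate every time integral on the intervals $I_j$ of Lemma \ref{lem:dual}, where $\|\se\|_{L^2}\le C\ep$, and sum the resulting geometric series. The term at $t=0$ is at most $C\kappa$. Since $|m-ha|\le C\se$, the first term on the right is at most $C\ep$.

For the last term, let $\xi$ be the mollification of $\nabla\zeta$ in $x$ at scale $\ep^{1/8}$. On $I_j\times\T^2$,
\[
\|\nabla\zeta-\xi\|_{L^2}\le C\ep^{1/8}e^{-cj},\qquad\|\xi\|_{L^\infty}+\|\partial_t\xi\|_{L^2}\le C\ep^{-1/8}e^{-cj},\qquad\|(\xi,\nabla\xi)\|_{L^2}\le Ce^{-cj}.
\]
Because $|\tilde b|\le C\se$, replacing $\nabla\zeta$ by $\xi$ costs $C\ep^{1/8}$. Lemma \ref{lem:flux} with $\eta=\ep^{1/2}$ gives
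\begin{equation}\label{bt}
\tilde b/\ep=\ep\partial_tp_0+\dv_xp_1+p_2/\ep,\qquad|p_2|/\ep\le C\big(\ep^{-7/8}\se+\ep^{-7/4}\se^2\big).
\end{equation}
After integration by parts, the terms with $p_0$ and $p_1$ contribute at most $C\ep$. This includes the end points in time, since $|p_0|\le C$ and $\sup_t\|\xi\|_{L^2}\le C$. The term with $p_2$ contributes at most $C(\ep^{1/8}+\ep^{1/4}\ep^{-1/8})$. Taking the supremum over the terminal data, we conclude that
\[
\sup_{[0,T]}\|m-h\rho\|_{H^{-2}}\le C\kappa.
\]
Hence $h(a-\rho)$ has norm at most $C\kappa$ in $L^2(I;H^{-2})$. Since $|\nabla_xa|\le\se/\ep$, it has norm at most $C$ in $L^2(I;H^1)$. Interpolation gives $\|a-\rho\|_{L^2(I\times\T^2)}\le C\kappa^{1/3}$. As $G-\rho=g+(a-\rho)$, the second estimate in \eqref{ap1} follows.

\subsection{Pointwise estimates}
We start with a localized form of the $L^2$-$L^\infty$ estimate of \cite{Guo}, at the scale of the mean free path.

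\begin{lemma}\label{lem:sup}
There is $\gamma>0$ such that, for $\delta_1$ small, the following holds. Let \eqref{A} hold on $[\tau_1,\tau_0]$, let $k\in\mathcal I$, and put $w=e^{-\gamma(|X-X_0|+\tau_0-\tau)}$. Then, on this interval,
\[
\|w(G-k)\|_\infty\le C\big(\|w(G-k)|_{\tau=\tau_1}\|_\infty+\ep+N\big),\qquad N^2=\int_{\tau_1}^{\tau_0}\!\int_\Omega w^2\|G-k\|_2^2\dd Y\dd\tau.
\]
\end{lemma}
\begin{proof}
Let $R=G-k$. Since $\Gamma(G,G)=\Gamma(G+k,R)$, the function $R$ solves \eqref{lin} with $\alpha=(a+k)/2$, $S=\Gamma(g,R)$ and $\|q\|_\infty\le C\ep$. Choose $\gamma$ with $\gamma(1+|v|)\le\rho_-\nu/4$, and set
\[
u=w|R|,\qquad N_1=\|u\|_\infty,\qquad N_2=\sup w|\Pi R|,\qquad N_0=\|u(\tau_1)\|_\infty+\ep+\delta_1N_1.
\]
By \eqref{mild} and \eqref{Gam},
\begin{equation}\label{u}
u\le e^{-c\nu s_b}N_2+CM^{-1/4}N_0+C\mathcal K,\qquad\mathcal K=\int_0^{s_*}e^{-c\nu s}(|K|u)(\tau-s,Y-sv,v)\dd s.
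\end{equation}

Let $u_2(\tau,Y)=\|u(\tau,Y,\cdot)\|_2$, extended by zero outside $[\tau_1,\tau_0]\times\Omega$. The two bounds in \eqref{K} imply $|K|u\le CM^{-5/16}N_1^{3/4}u_2^{1/4}$. We use Minkowski's and H\"older's inequalities and the change of variables $v\mapsto Y-sv$. For $Y$ in $\Omega$ or on a wall, we get
\begin{align*}
\|\mathcal K\|_2&\le CN_1^{3/4}\int_0^\infty e^{-cs}\Big(\int M^{3/8}u_2^{1/2}(\tau-s,Y-sv)\dd v\Big)^{1/2}\dd s\\
&\le CN_1^{3/4}\int_0^\infty e^{-cs}s^{-3/8}\|u_2(\tau-s)\|_{L^2(\Omega)}^{1/4}\dd s\le CN_1^{3/4}N^{1/4}.
\end{align*}
Apply $\Pi$ to \eqref{u}. By \eqref{contr} and $\Pi\mathcal K\le C\|\mathcal K\|_2$, we have $c_0N_2\le C(N_0+N_1^{3/4}N^{1/4})$. Taking the norm $\|\cdot\|_2$ in \eqref{u}, we then see that $\sup u_2\le C(N_0+N_1^{3/4}N^{1/4})$.

Finally, \eqref{K} gives $M^{1/4}\mathcal K\le C\min\{\nu^{-2}N_1,\,M^{-1/4}\sup u_2\}$. We use the first bound for large $|v|$ and the second otherwise. Then \eqref{u} yields
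\[
N_1\le\tfrac12N_1+C(N_0+N_1^{3/4}N^{1/4}).
\]
Young's inequality and the smallness of $\delta_1$ finish the proof.
\end{proof}

The constant $\delta_1$ is now fixed. The next lemma passes from one scale to a smaller one.

\begin{lemma}\label{lem:step}
There are $\vartheta\in(0,1/4)$, $r_2\ge r_1$, $\delta_2>0$ and $C_0>0$ with the following property. Let $r\ge r_2$ and $k\in\R$, let \eqref{A} hold on $[\tau_0-r^2,\tau_0]$, and suppose that $\lambda:=E(r;k)+\ep r\le\delta_2$. Then there is $k'\in\R$ such that
\[
|k'-k|\le C_0\lambda,\qquad E(\vartheta r;k')+\ep\vartheta r\le\lambda/2.
\]
\end{lemma}
\begin{proof}
Consider any sequence of solutions and parameters as in the statement, with $r\to\infty$ and $\lambda\to0$. We omit the index and pass to subsequences freely. Note that $\ep r\to0$.

By the mean value theorem, there is $\tau_1\in[\tau_0-r^2,\tau_0-\frac34r^2]$ with $\cE_r(\tau_1;k)\le4\lambda^2$. We restart at $\tau_1$ and apply Lemma \ref{lem:energy}. Introduce
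\[
s=\frac{\tau-\tau_0}{r^2},\qquad\bar x=\frac{X-X_0}r,\qquad\sigma=\frac{a-k}\lambda,\qquad\bar\se=\frac r\lambda\se.
\]
Then $|\nabla_{\bar x}\sigma|\le\bar\se$, and
\begin{equation}\label{resc}
\sup_{-1/2\le s\le0}\int e^{-|\bar x|}\sigma^2\dd\bar x+\int_{-1/2}^0\int e^{-|\bar x|}\bar\se^2\dd\bar x\dd s\le C.
\end{equation}
In these variables $H$ tends to a constant $\bar h$ in $C^1_{loc}$. Also $k\to\bar k\in\mathcal I$, and $a\to\bar k$ in $L^2_{loc}$.

The conservation of mass becomes
\begin{equation}\label{massr}
\partial_s\frac{m-kH}\lambda+\dv_{\bar x}\frac{rb}\lambda=0,\qquad\frac{m-kH}\lambda=H\sigma+O(\bar\se/r),\qquad\frac{r|b|}\lambda\le C\bar\se.
\end{equation}
By the Aubin-Lions lemma, $H\sigma$ is precompact in $L^2(-\frac12,0;H^{-1}_{loc})$. It is also bounded in $L^2(-\frac12,0;H^1_{loc})$. So $\sigma\to\bar\sigma$ strongly in $L^2(-\frac12,0;L^2_{loc})$ and weakly in $L^2(-\frac12,0;H^1_{loc})$.

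To identify the limit, write
\[
\frac{rb}\lambda=\frac{\ep r}{2\lambda}HaU-H^2D(Ha)\nabla_{\bar x}\sigma+\frac{r\tilde b}\lambda.
\]
Since $\ep r\le\lambda$, the first term tends to a constant vector. For fixed $\eta$, Lemma \ref{lem:flux} gives
\[
\frac{r\tilde b}\lambda=r^{-2}\partial_sO(\bar\se)+r^{-1}\dv_{\bar x}O(\bar\se)+O\Big(\eta^{1/4}\bar\se+\eta^{-3/2}\frac\lambda r\bar\se^2\Big).
\]
As $\eta$ is arbitrary, $r\tilde b/\lambda\to0$ in the sense of distributions. Therefore \eqref{massr} gives
\[
\partial_s\bar\sigma=\bar hD(\bar h\bar k)\Delta\bar\sigma\qquad\text{on }(-\tfrac12,0)\times\R^2,
\]
with a diffusivity between $c$ and $C$.

By \eqref{resc} and the interior estimates for the heat equation,
\[
|\bar\sigma|+|\nabla\bar\sigma|+|\partial_s\bar\sigma|\le C_0e^{|\bar x|/2}\qquad\text{for }-\tfrac14\le s\le0,
\]
where $C_0$ does not depend on the sequence. Take $k'=k+\lambda\bar\sigma(0,0)$, so that $(G-k')/\lambda=\sigma-\bar\sigma(0,0)+g/\lambda$. The contribution of $g/\lambda$ to $E(\vartheta r;k')/\lambda$ is $O(1/r)$ for fixed $\vartheta$. For $\vartheta<1/4$, \eqref{resc} makes the contribution of large $|\bar x|$ uniformly small. Hence
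\[
\limsup\frac{E(\vartheta r;k')^2}{\lambda^2}\le\frac C{\vartheta^4}\int_{-\vartheta^2}^0\int e^{-|\bar x|/\vartheta}|\bar\sigma-\bar\sigma(0,0)|^2\dd\bar x\dd s\le C_1\vartheta^2,
\]
where $C_1$ does not depend on the sequence either.

Fix $\vartheta<1/4$ with $C_1\vartheta^2<1/16$. If no choice of $r_2$ and $\delta_2$ worked for these $\vartheta$ and $C_0$, there would be a sequence of counterexamples with $r\to\infty$ and $\lambda\to0$. This contradicts the last estimate, since $\ep\vartheta r\le\lambda/4$.
\end{proof}

We may enlarge $r_2$ so that $2\gamma\vartheta r_2\ge1$. Iteration now gives a pointwise bound whose constant does not depend on the scale.

\begin{corollary}\label{cor:sup}
Under the assumptions of Lemma \ref{lem:step}, if $k\in\mathcal I$, then
\[
\big\|\mathbf 1_{B_1}(G(\tau_0)-k)\big\|_\infty\le C\big(E(r;k)+\ep r+\|w(G-k)|_{\tau=\tau_0-r^2}\|_\infty\big).
\]
\end{corollary}
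\begin{proof}
Let $s_i=\vartheta^ir$, and let $l$ be the first index with $s_l<r_2$. Lemma \ref{lem:step} gives constants $k_0=k,k_1,\dots,k_l$ with
\[
E(s_i;k_i)+\ep s_i\le2^{-i}\lambda,\qquad|k_{i+1}-k_i|\le C_02^{-i}\lambda.
\]
Hence $E(s_i;k)\le C\lambda$ for $0\le i\le l$. Split $[\tau_0-r^2,\tau_0]$ at the times $\tau_0-s_i^2$, and use $e^{-2\gamma|X-X_0|}\le2\pi s_i^2\psi_{s_i}$. The quantity $N$ of Lemma \ref{lem:sup}, with $\tau_1=\tau_0-r^2$, satisfies
\[
N^2\le C\lambda^2\Big(s_l^4+\sum_{i<l}s_i^4e^{-2\gamma\vartheta^2s_i^2}\Big)\le C\lambda^2.
\]
Lemma \ref{lem:sup} and the weak-$*$ continuity in time give the result.
\end{proof}

\paragraph{Proof of \eqref{ap2}:}
Put $\ell=\kappa^{1/9}$. Fix $t_0=\ep^2\tau_0\in[0,T]$ and $x_0=\ep X_0$, and let $k=\rho(t_0,x_0)$. By \eqref{Rbd},
\begin{equation}\label{lip}
|\rho(t,x)-k|\le C(|t-t_0|+|x-x_0|).
\end{equation}
Since $X_0$ is arbitrary, it suffices to estimate $G(\tau_0)-k$ over $B_1$. We distinguish three cases. In the last two, the smallness of $\ep$ and $\delta^{in}$ ensures that $\lambda\le\delta_2$.

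If $\tau_0\le r_2^2$, Proposition \ref{prop:loc} gives the bound $C(\delta^{in}+\ep)$.

If $\tau_0>r_2^2$ and $t_0<\ell^2$, take $r=\sqrt{\tau_0}$, so that $\ep r\le\ell$. By \eqref{lip}, $\cE_r(0;k)\le C(\delta^{in}+\ell)^2$ and $\|w(G-k)|_{\tau=0}\|_\infty\le C(\delta^{in}+\ell)$. Lemma \ref{lem:energy} gives $E(r;k)\le C(\delta^{in}+\ell)$. Corollary \ref{cor:sup} then gives the bound $C(\delta^{in}+\ell)$.

If $t_0\ge\ell^2$, take $r=\ell/\ep\ge\ep^{-1/2}$. The periodization of $e^{-|x-x_0|/\ell}$ is bounded, so \eqref{ap1} and \eqref{lip} imply
\[
E(r;k)\le C\big(\ell^{-2}\kappa^{1/3}+\ell\big)\le C\ell.
\]
The last term in Corollary \ref{cor:sup} is at most $Ce^{-\gamma r^2}\le C\ep$. We obtain the bound $C\ell$.

This proves \eqref{ap2}, and the proof of Theorem \ref{thm:apriori} is complete.

\section{Proof of Theorem \ref{thm1}}\label{sec:3}
Let $\tau^*$ be the supremum of the times up to which \eqref{G} has a nonnegative solution with $\|G-\rho\|_\infty\le\delta_*$. For small $\ep_0$ and $\delta_0$, Proposition \ref{prop:loc} gives $\tau^*\ge1$. On $[0,\tau^*)$, Theorem \ref{thm:apriori} gives
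\begin{equation}\label{fin}
\|(G-\rho)(\tau)\|_\infty\le C(\delta^{in}+\kappa^{1/9})\le C\big(\delta_0+(\ep_0^{1/8}+\delta_0)^{1/9}\big),
\end{equation}
where $C$ does not depend on $\tau^*$.

Suppose that $\tau^*<\infty$. If $\ep_0$ and $\delta_0$ are small enough, \eqref{fin} allows us to apply Proposition \ref{prop:loc} with $\tau_1=\tau^*-\frac12$ and $T_0=1$. The resulting solution satisfies $\|G-\rho\|_\infty\le\delta_*$ up to the time $\tau^*+\frac12$. This contradicts the definition of $\tau^*$.

Hence $\tau^*=\infty$. Since $M^{1/4}(G-\rho)=M^{-3/4}(F^\ep-\rho M)$, estimate \eqref{fin} is \eqref{main1}. Uniqueness follows from Proposition \ref{prop:loc}, applied on successive unit intervals. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:4}
By Section \ref{sec:3}, Theorem \ref{thm:apriori} applies for every $T>0$. Thus \eqref{main2} follows from \eqref{ap2}.

Next, fix $s>0$ and apply \eqref{diff} to the two solutions $\rho(\cdot+s)$ and $\rho$ of \eqref{R}. With $\zeta$ as in Lemma \ref{lem:dual},
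\[
\int h\big(\rho(T+s)-\rho(T)\big)\zeta_T\dd x=\int h\big(\rho(s)-\rho^{in}\big)\zeta(0)\dd x.
\]
The two solutions have the same mass, so the right-hand side is at most $C\operatorname{osc}\zeta(0)\le Ce^{-cT}$. Hence $\|h(\rho(T+s)-\rho(T))\|_{H^{-2}}\le Ce^{-cT}$, uniformly in $s$. By interpolation with \eqref{Rbd}, $\rho(t)$ converges uniformly and exponentially fast to a Lipschitz function $\rho_\infty\ge\rho_-$ with the same mass. Passing to the limit in \eqref{R} shows that $\rho_\infty$ is a steady solution. Now \eqref{main3} follows from \eqref{main2} for $t\ge\kappa^{2/9}$, and from \eqref{main1} for smaller $t$.

Finally, suppose that $\kappa\to0$. The flux in the statement is $b/\ep=\cJ[a]+\tilde b/\ep$, and it is bounded in $L^2((0,T)\times\T^2)$ by \eqref{ap1}. The same estimate shows that $a\to\rho$ strongly in $L^2((0,T)\times\T^2)$ and weakly in $L^2(0,T;H^1)$. Since $a\in\mathcal I$, we get $\cJ[a]\rightharpoonup\cJ[\rho]$. By \eqref{ap1} and \eqref{bt}, $\tilde b/\ep\to0$ in the sense of distributions. Therefore $b/\ep\rightharpoonup\cJ[\rho]$. \qed

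\end{document}
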